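\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}

\title{Lattices with dense projections in products of boundary $2$-transitive automorphism groups of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_1$ and $G_2$ be closed simple automorphism groups of two regular trees of degree at least $12$, both $2$-transitive on the ends and with local actions containing the alternating group. We prove that $G_1\times G_2$ always contains a lattice with dense projections, and that it contains a cocompact one if and only if the vertex stabilizers of both factors are topologically finitely generated. For a set of degrees of density one, this decides, up to finite index, which pairs of boundary $2$-transitive groups are the closures of the projections of a lattice. The question goes back to Burger, Mozes and Zimmer.
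\end{abstract}

\tableofcontents

\section{Introduction}

Let $T_1$ and $T_2$ be regular trees of finite degrees $d_1$ and $d_2$, and let $G_r$ be a closed simple subgroup of $\Aut(T_r)$ for $r=1,2$. We study when $G_1\times G_2$ contains a lattice whose two projections are dense. We give a complete answer when $d_1,d_2\geq 12$ and both groups belong to the class described by Radu in \cite{Rad17}. For almost all degrees, this class contains every closed group that is $2$-transitive on the ends of the tree.

The \emph{Basic Question} of Burger, Mozes and Zimmer \cite{BMZ09} asks which groups arise as closures of projections of cocompact lattices in $\Aut(T_1)\times\Aut(T_2)$. Caprace and Monod ask more broadly which products of non-discrete compactly generated simple groups contain lattices with dense projections, and single out the case of two trees \cite[Problem~6.1]{CM18}. There is one evident obstruction, observed by Burger and Mozes \cite{BM00b}: in the cocompact case, the vertex stabilizers of $G_1$ and $G_2$ must be topologically finitely generated. This excludes, for instance, the group $\Aut(T)^+$ of all type-preserving automorphisms.

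Positive results have concerned particular groups. Outside the arithmetic world, Burger and Mozes realized the universal groups $U(\Alt(d))$ for large even $d$ \cite{BM00b}. The closest work to ours is \cite{Rad20}, where Radu computes the projections of many vertex-transitive lattices and shows that infinitely many of his groups on the $6$-regular tree occur, provided that the degree of the second tree may vary. Lazarovich, Levcovitz and Margolis construct many more irreducible lattices, with degrees tending to infinity \cite{LLM23}. Kac--Moody theory supplies non-uniform lattices \cite{CG99,Rem99}. Here both trees and both groups are given in advance.

\subsection*{Main results}

Let $T$ be the $d$-regular tree with $d\geq 6$, and let $V_0\sqcup V_1$ be the partition of its vertices into two \textbf{types}. We write $E(v)$ for the set of edges at $v$, and $S(v,n)$ and $B(v,n)$ for spheres and balls. A \textbf{Radu group} is a closed subgroup $H\leq \Aut(T)$ which is $2$-transitive on $\partial T$ and in which each vertex stabilizer $H(v)$ induces at least $\Alt(E(v))$.

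An \textbf{orientation} $\omega$ of $T$ is a choice, at each vertex $v$, of an ordering of $E(v)$ up to even permutations. For $g\in\Aut(T)^+$, let $c_\omega(g)(v)\in\F_2$ be $0$ if $g\colon E(v)\to E(g(v))$ respects the orientation, and $1$ otherwise.

\begin{definition*}[Radu]
Let $Y_0,Y_1$ be finite subsets of $\Z_{\geq0}$ and set $\tau_t:=(t+\max Y_t)\bmod 2$, with $\max\varnothing:=0$. The group $G_\omega(Y_0,Y_1)$ consists of all $g\in\Aut(T)^+$ such that
$$\sum_{n\in Y_t}\ \sum_{u\in S(v,n)}c_\omega(g)(u)=0\qquad\text{for $t\in\{0,1\}$ and all $v\in V_{\tau_t}$.}$$
\end{definition*}

By \cite{Rad17}, these are exactly the simple Radu groups, and every Radu group has a subgroup of finite index of this form. Our first result says that the obstruction of Burger and Mozes is the only one.

\begin{maintheorem}\label{main:cocompact}
Let $d_1,d_2\geq10$ and let $G_r\leq\Aut(T_r)$ be a simple Radu group for $r=1,2$. The following are equivalent.
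\begin{enumerate}[(i)]
\item $G_1\times G_2$ contains a cocompact lattice with dense projections.
\item The vertex stabilizers of $G_1$ and $G_2$ are topologically finitely generated.
\item Each $G_r$ is of the form $G_\omega(Y_0,Y_1)$ with $Y_0$ and $Y_1$ non-empty (the sets depending on $r$).
\end{enumerate}
In that case $G_1\times G_2$ contains infinitely many pairwise non-isomorphic torsion-free cocompact lattices with dense projections.
\end{maintheorem}

Without cocompactness, there is no obstruction at all.

\begin{maintheorem}\label{main:nonuniform}
Let $d_1,d_2\geq12$ and let $G_r\leq\Aut(T_r)$ be a simple Radu group for $r=1,2$. Then $G_1\times G_2$ contains a non-uniform lattice with dense projections.
\end{maintheorem}

In particular $\Aut(T_1)^+\times\Aut(T_2)^+$ contains a lattice with dense projections. We know of no earlier example of such a lattice.

Let $\Theta$ be the set of integers $d\geq6$ such that every $2$-transitive group of degree $d$ contains $\Alt(d)$. It has density one and its least element is $34$. For $d\in\Theta$, every closed boundary $2$-transitive group is a Radu group \cite[Section~1 and Appendix~B]{Rad17}. Passing to the simple subgroups of finite index, we obtain the following.

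\begin{maincorollary}
Let $d_1,d_2\in\Theta$ and let $L_r\leq\Aut(T_r)$ be closed and $2$-transitive on $\partial T_r$. Then $L_1\times L_2$ contains a lattice whose projections have closures of finite index in $L_1$ and $L_2$. Such a lattice can be chosen cocompact if and only if the vertex stabilizers of $L_1$ and $L_2$ are topologically finitely generated.
\end{maincorollary}

We do not treat smaller degrees or semiregular trees, and we do not determine which finite extensions of the simple groups occur as closures. Our lattices have many orbits of vertices. This is unavoidable, since a fixed product of trees has, up to conjugacy, only finitely many lattices acting freely on the vertices with a given number of orbits.

\subsection*{Structure of the paper}

The main idea of \cite{Rad17} is that alternating local actions force a boundary $2$-transitive group to be so large that only linear conditions on signs remain to be determined. We use this in the opposite direction. To prescribe the closure of a projection, it is enough to make it large on balls of radius $2$ and to prescribe one function with values in $\F_2$. The two tasks can be separated, because a pair of parallel edges is invisible modulo $2$.

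Section~\ref{sec:signs} expresses the sign conditions as a left ideal in an algebra, and realizes every such ideal by functions on a line. Section~\ref{sec:ball} gives a criterion for boundary $2$-transitivity. Section~\ref{sec:switch} describes a local modification of square complexes. In Section~\ref{sec:construction} we apply it to a reducible lattice whose quotient contains many copies of the line, joined by parallel edges. The projections are computed in Section~\ref{sec:projections}. Altering a few squares of a product complex in order to obtain alternating local actions is a device that we take from \cite{BM00b} and \cite{LLM23}.

\section{Sign conditions}\label{sec:signs}

Throughout this section and the next, $T$ is the $d$-regular tree with $d\geq 6$.

\subsection{The algebra \texorpdfstring{$\Pi$}{Pi}}

Let $\Pi$ be the $\F_2$-algebra generated by $e_0,e_1,\Delta$ subject to $e_0+e_1=1$, $e_0e_1=0$ and $e_0\Delta=\Delta e_1$. It is spanned by the elements $\Delta^ne_t$. It acts on the $\F_2$-valued functions on the vertices of $T$: the element $e_t$ multiplies by the indicator of $V_t$, and $\Delta$ sums over the neighbors. This action commutes with $\Aut(T)^+$.

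Summation over spheres of radius $n$ is the operator $p_n(\Delta)$, for a monic polynomial $p_n$ of degree $n$. Given $Y_0$ and $Y_1$, set
$$\rho_t:=e_{\tau_t}\sum_{n\in Y_t}p_n(\Delta)\qquad\text{and}\qquad J:=\Pi\rho_0+\Pi\rho_1 .$$
Then $G_\omega(Y_0,Y_1)=\{g\in\Aut(T)^+\mid Jc_\omega(g)=0\}$. If $Y_t\neq\varnothing$, then $\rho_t$ equals $\Delta^{\max Y_t}e_t$ plus terms of lower degree. Hence $\Pi/J$ is finite when $Y_0$ and $Y_1$ are both non-empty.

The difference of two orientations is a function with values in $\F_2$, and $c_\omega(g)=g^*\omega-\omega$.

\begin{lemma}\label{lem:orient}
Let $v$ be a vertex and $\omega$ an orientation.
\begin{enumerate}[(i)]
\item Every function $f$ equals $c_\omega(g)$ for some $g$ fixing $v$. If $f$ vanishes on $B(v,n-1)$, then $g$ can be chosen to fix $B(v,n)$ pointwise. In particular $\Aut(T)(v)$ is transitive on orientations.
\item For $\rho\in\Pi$, the map $g\mapsto(\rho\, c_\omega(g))(v)$ is a homomorphism on $\Aut(T)(v)$, and it does not depend on $\omega$.
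\end{enumerate}
\end{lemma}

\begin{proof}
For (i), define $g$ on larger and larger balls. On reaching a vertex $u$, the image of at most one edge at $u$ has been chosen, so $g$ extends to $E(u)$ with either sign. For (ii), note that $c_\omega(gh)=c_\omega(g)\circ h+c_\omega(h)$, and that changing $\omega$ by a function $\eta$ adds $\eta+\eta\circ g$ to $c_\omega(g)$. Now use $\rho(f\circ g)=(\rho f)\circ g$.
\end{proof}

The following is \cite[Theorems~A and~B$'$, with Definition~4.1]{Rad17}. It is stated there in terms of legal colorings, but only the orientation defined by the coloring matters.

\begin{theorem}[Radu]\label{thm:radu}
Each $G_\omega(Y_0,Y_1)$ is a simple Radu group. If $H\leq\Aut(T)^+$ is a Radu group, then there exist $\omega$, $Y_0$ and $Y_1$ such that $H$ contains $G_\omega(Y_0,Y_1)$ with finite index, and such that $\rho_t\,c_\omega(g)$ is constant on $V_{\tau_t}$ for all $g\in H$ and $t\in\{0,1\}$.
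\end{theorem}

\subsection{The obstruction}

\begin{proposition}\label{prop:obstruction}
In Theorem~\ref{main:cocompact}, (i) implies (ii) and (ii) implies (iii).
\end{proposition}

\begin{proof}
The first implication is the argument of Burger and Mozes. If $\Gamma$ is as in (i), then $\Gamma\cap(G_1(v)\times G_2)$ is a cocompact lattice in a compactly generated group. It is therefore finitely generated, and it projects densely to $G_1(v)$.

For the second, let $G=G_\omega(Y_0,Y_1)$ with $Y_t=\varnothing$. Fix $v$, and take $n$ with $S(v,n)\subseteq V_t$. We claim that some $f$ with $Jf=0$ vanishes on $B(v,n-1)$ and takes the value $1$ exactly once on $S(v,n)$. This is clear if $Y_{1-t}=\varnothing$. Otherwise put $m=\max Y_{1-t}$ and let $u\in V_{\tau_{1-t}}$ be at distance $j$ from $v$. The condition $(\rho_{1-t}f)(u)=0$ involves only $B(v,j+m)$. The vertices that it involves on $S(v,j+m)$ form a non-empty subset of $V_{1-t}$, so $j+m\neq n$. These subsets are disjoint for distinct $u\in S(v,j)$. So $f$ can be defined sphere by sphere.

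Lemma~\ref{lem:orient} gives $g_n\in G(v)$ with $c_\omega(g_n)=f$. The continuous characters $\chi_j(g):=(p_j(\Delta)c_\omega(g))(v)$ of $G(v)$ satisfy $\chi_j(g_n)=0$ for $j<n$ and $\chi_n(g_n)=1$. They thus span an infinite-dimensional space, and $G(v)$ is not topologically finitely generated.
\end{proof}

\subsection{Functions on a line}

We also let $\Pi$ act on functions $\varphi\colon\Z\times\{0,1\}\to\F_2$. The element $e_t$ multiplies by the indicator of $\Z\times\{t\}$, and
\begin{equation}\label{eq:line}
(\Delta\varphi)(y,i):=\varphi(y+1,1-i)+\varphi(y-1,1-i)+d\,\varphi(y,1-i).
\end{equation}

\begin{lemma}\label{lem:line}
For every left ideal $J$ of $\Pi$, there is a finite set $\Phi$ of functions, invariant under $y\mapsto1-y$, such that
$$J=\{\rho\in\Pi\mid\rho\varphi=0\text{ for all }\varphi\in\Phi\}.$$
If $\Pi/J$ is finite, these functions are periodic in $y$.
\end{lemma}

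\begin{proof}
Define $q_y\in\F_2[X]$ for $y\in\Z$ by $q_0=q_1=1$ and $q_{y+1}+q_{y-1}=(X+d)q_y$. Then $q_{1-y}=q_y$, and $q_y$ has degree $y-1$ for $y\geq1$. For a linear form $\lambda$ on $U:=\Pi/J$ and $u\in U$, set
$$F_\lambda(u)(y,i):=\lambda\big(q_y(\Delta)e_iu\big).$$
The recursion and the relation $e_i\Delta=\Delta e_{1-i}$ show that $F_\lambda$ is $\Pi$-linear. Since the elements $q_y(\Delta)e_i$ span $\Pi$, its kernel is $\{u\mid\lambda(\Pi u)=0\}$.

As an $\F_2[\Delta]$-module, $U$ is finitely generated, so its torsion submodule is finite. Take finitely many forms separating the points of this submodule. For each of the countably many non-torsion $u$, the space $\Pi u$ is infinite-dimensional. We can therefore pick one vector in each of these spaces so that the chosen vectors are linearly independent, and add a form equal to $1$ on all of them. The maps $F_\lambda$ given by these finitely many forms have no common kernel. Let $\Phi$ consist of the functions $F_\lambda(1+J)$.

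If $U$ is finite, the pair $(q_y(\Delta),q_{y+1}(\Delta))$ of endomorphisms of $U$ evolves by a permutation of a finite set, so it is periodic.
\end{proof}

\section{From a ball of radius \texorpdfstring{$2$}{2} to the boundary}\label{sec:ball}

For $H\leq\Aut(T)$, write $H_n(v)$ for the pointwise stabilizer of $B(v,n)$. A non-discrete edge-transitive group with alternating local actions need not be $2$-transitive on $\partial T$ \cite[Section~1]{Rad17}, so we need a criterion. Its proof adapts the induction of \cite[Section~3]{BM00a} and \cite[Proposition~2.10]{Rad17}.

We use the following fact \cite[Lemma~2.5]{Rad17}. Let $I$ be finite, and suppose that the projection of $A\leq\Sym(d-1)^I$ to each factor contains $\Alt(d-1)$. Then $A\cap\Alt(d-1)^I$ is a \emph{product of subdiagonals}: there is a partition of $I$ such that this group is a direct product of subgroups, one supported on each part and projecting isomorphically onto $\Alt(d-1)$ in each coordinate of that part.

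\begin{proposition}\label{prop:ball}
Let $H\leq\Aut(T)^+$ be closed and induce at least $\Alt(E(v))$ at each vertex $v$. Suppose that for each type there are a vertex $v$ of that type, a neighbor $v'$, and an element of $H_1(v)\cap H_1(v')$ outside $H_2(v)$. Then $H$ is a Radu group.
\end{proposition}

\begin{proof}
The group $H$ is transitive on $V_0$ and on $V_1$. Root the tree at $v$ and let $C(z)$ be the set of children of $z$. View $A_n(v):=H_n(v)/H_{n+1}(v)$ as a subgroup of $\prod_{z\in S(v,n)}\Sym(C(z))$, and let $D_n(v)$ be its intersection with $\prod_z\Alt(C(z))$. We show by induction on $n\geq1$ that $D_n(v)=\prod_z\Alt(C(z))$ for all $v$. It follows that each $H(v)$ is transitive on all spheres around $v$, hence on $\partial T$, and then $H$ is $2$-transitive on $\partial T$ by \cite[Lemma~3.1.1]{BM00a}.

Let $n=1$. The projection of $A_1(v)$ to $\Sym(C(z))$ is normalized by $\Alt(C(z))$. It is non-trivial for one $z$, hence for all, so it contains $\Alt(C(z))$. Thus $D_1(v)$ is a product of subdiagonals. Its partition is invariant under the primitive action of $H(v)$ on $S(v,1)$, so it is enough to exclude the partition with one part. In that case, an element of $A_1(v)$ with trivial $v'$-coordinate would centralize $D_1(v)$, and so would be trivial. This contradicts the hypothesis.

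Let $n\geq2$. Fix $z\in S(v,n)$ and let $u$ be the neighbor of $v$ in the direction of $z$. By induction, for $\sigma\in\Alt(C(z))$ there is $g_\sigma\in H_{n-1}(u)$ acting as $\sigma$ on $C(z)$ and trivially on the rest of $S(u,n)$. There is also $h\in H_{n-1}(v)$ acting on $S(v,n)$ as a $3$-cycle on $z$ and two of its siblings. The restrictions of $g_\sigma$ and $h$ to $B(v,n)$ have disjoint supports. Hence $g_\sigma hg_\sigma^{-1}h^{-1}$ lies in $H_n(v)$, and it acts as $\sigma$ on $C(z)$. So $D_n(v)$ is a product of subdiagonals, with an $H(v)$-invariant partition.

The element $g_\sigma$ fixes $v$, so it normalizes $D_n(v)$. Its commutators with $D_n(v)$ have trivial coordinates at the siblings of $z$ and, if $\sigma\neq1$, some of them have a non-trivial coordinate at $z$. Thus no part contains two siblings. Suppose that a part contains two vertices $z,z'$ with different parents. By induction, some element of $H_{n-1}(v)$ fixes $z$ and sends $z'$ to a sibling, which then lies in the same part. This is a contradiction, so all parts are singletons.
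\end{proof}

\section{Square complexes and switches}\label{sec:switch}

In all our square complexes, each vertex has a type $(i,j)\in\{0,1\}^2$. A horizontal edge joins types $(0,j)$ and $(1,j)$, and a vertical edge joins types $(i,0)$ and $(i,1)$. Each square has a bottom ($j=0$), a top ($j=1$), a left side ($i=0$) and a right side ($i=1$). All group actions preserve types.

The complex is \textbf{complete} if every vertex lies on $d_1$ horizontal and $d_2$ vertical edges, and each pair formed by a horizontal and a vertical edge at a vertex is the corner of exactly one square. A simply connected complete complex is isomorphic to $T_1\times T_2$ \cite{BM00b,Wis07}. In a complete complex, the squares along a vertical edge define a bijection between the sets of horizontal edges at its two endpoints, called its \textbf{holonomy}. Horizontal edges have a holonomy in the same way.

A \textbf{horizontal switch} consists of a set of squares with a common left side and a common right side, and a permutation $\pi$ of this set. To \emph{perform} it, we reattach each of these squares $\sigma$ so that its top becomes the former top of $\pi(\sigma)$. We regard $\pi$ as a permutation of the bottoms. The following properties are immediate.
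\begin{enumerate}[(S1)]
\item The $1$-skeleton and the set of corners are unchanged, so completeness is preserved.
\item The holonomy along the common left side and along the common right side is composed with $\pi$. No other holonomy changes.
\item Every square keeps its left and right sides.
\end{enumerate}
A \textbf{vertical switch} is defined by exchanging the two directions. Switches on disjoint sets of squares can be performed simultaneously.

We also need switches in quotients by actions that are not free.

\begin{lemma}\label{lem:develop}
Let $Q$ act with finite vertex stabilizers on a connected complete complex $\widehat Z$. Let $Z$ be obtained from $Q\backslash\widehat Z$ by disjoint switches, all of whose vertices are images of vertices with trivial stabilizer. Then there is a group $\Gamma$ acting on $T_1\times T_2$ with quotient $Z$, whose quotient complex of groups agrees with that of $Q$ outside the interiors of the switched squares.
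\end{lemma}

\begin{proof}
The stabilizer of a cell fixes it pointwise, so $Q\backslash\widehat Z$ carries a complex of groups. The switched squares and all their faces have trivial groups, so after reattaching them we have a complex of groups over $Z$. By (S1), the link of each vertex in its local development is still complete bipartite. This complex of groups is therefore non-positively curved, and hence developable \cite[Theorem~III.$\mathcal C$.4.17]{BH99}. Its simply connected development is complete.
\end{proof}

\section{Construction of the lattices}\label{sec:construction}

\subsection{Two actions on products}

For $k\geq2$, let $D_k$ be the dihedral group generated by the permutations
$$(h,h')\mapsto(h+1,h'-1)\qquad\text{and}\qquad(h,h')\mapsto(1-h,-h')$$
of $(\Z/2k\Z)^2$. It acts transitively on each coordinate and freely on the product. The orbit of $(h,h')$ is determined by $x=h+h'$ up to $x\mapsto1-x$, so we number the orbits by $x\in\{1,\dots,k\}$. Changing one coordinate by $+1$ and by $-1$ leads from the orbit $x$ to the orbits $x-1$ and $x+1$ in some order, where $0$ is read as $1$ and $k+1$ as $k$.

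We need a second group $R$, acting transitively on two sets $\Omega_1$ and $\Omega_2$. Each $\Omega_r$ carries an $R$-invariant family of \textbf{arcs}, with $e$ arcs leaving and $e$ arcs entering each point. Put $W:=R\backslash(\Omega_1\times\Omega_2)$, and call $y\in W$ \textbf{free} if its points have trivial stabilizers. There are two cases.

\begin{description}
\item[Case A.] Let $R=D_N$ with $N\geq 2$, and $\Omega_1=\Omega_2=\Z/2N\Z$. There are $e=4$ arcs leaving $p$: one to $p+1$, one to $p-1$, and two to $p$ itself, indexed by the two orderings of $\{p+1,p-1\}$.
\item[Case B.] Let $R=\PSL_2(\F_3[t,t^{-1}])$, and let $\Omega_1,\Omega_2$ be the sets of chambers (that is, edges) of its Bruhat--Tits trees at $0$ and $\infty$. There is an arc from each chamber to each of the $e=6$ adjacent chambers.
\end{description}

\begin{lemma}\label{lem:pair}
The following hold in both cases, for $r=1,2$.
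\begin{enumerate}[(i)]
\item The arcs connect $\Omega_r$. The stabilizer of a point induces even permutations of the arcs leaving it, and of those entering it.
\item The stabilizers in $\Omega_1\times\Omega_2$ are finite, and the sum over $W$ of the inverses of their orders is finite.
\item There are two $R$-orbits of arcs in $\Omega_r$. Each contains an arc along which the $r$-th coordinate of some pair in a free orbit can be moved without changing the orbit of the pair.
\item There is a surjection $\Z\to W$, depending on $r$, with the following property. If $\varphi\colon W\to\F_2$ and a pair lies in the orbit $y$, then the sum of $\varphi$ over the $e$ pairs obtained by moving its $r$-th coordinate along an arc (all forwards, or all backwards) is $\varphi(y+1)+\varphi(y-1)$.
\end{enumerate}
In Case~A, every orbit is free, and the functions on $W$ are the functions on $\Z$ invariant under $y\mapsto1-y$ and $y\mapsto y+2N$. In Case~B, the map $\Z\to W$ is a bijection.
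\end{lemma}

\begin{proof}
In Case~A, the stabilizer of $p$ is generated by a reflection, which acts on the four arcs as a double transposition. The other assertions follow from the description of the orbits of $D_N$, the two arcs from $p$ to itself cancelling in (iv).

In Case~B, the two trees form a twin building on which $R$ acts strongly transitively \cite[Section~6.12]{AB08}. We use its standard properties. The codistance identifies $W$ with the infinite dihedral group $\langle r_0,r_1\rangle$. A pair at codistance $y$ has a stabilizer of order $3^{\ell(y)}$, where $\ell$ is the word length, since the diagonal subgroup of $\PSL_2(\F_3)$ is trivial. This gives (ii). For each $j$, a chamber stabilizer induces the cyclic group of order $3$ on the three $r_j$-adjacent chambers, which gives (i).

Replace the first chamber of a pair at codistance $y$ by its three $r_j$-neighbors. If $\ell(r_jy)<\ell(y)$, all three resulting pairs have codistance $r_jy$. Otherwise one has codistance $r_jy$ and two have codistance $y$. Taking $y=1$ gives (iii). The sum in (iv) is $\varphi(r_0y)+\varphi(r_1y)$, and the Cayley graph of $W$ is a line. For $r=2$, multiply on the right instead.
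\end{proof}

\subsection{The reducible complex}

Assume that $d_r\geq e+6$ for $r=1,2$. Let $X_r$ be the $d_r$-regular bipartite graph with vertex set $\Z/2k\Z\times\Omega_r\times\{0,1\}$ and with the following edges at $(h,p,0)$:
\begin{itemize}
\item two numbered \textbf{short} edges to $(h+1,p,1)$, and two to $(h-1,p,1)$;
\item a \textbf{long} edge to $(h,p',1)$ for each arc from $p$ to $p'$;
\item $d_r-e-4\geq2$ \textbf{flat} edges to $(h,p,1)$, labelled $o_1,o_2,\dots$
\end{itemize}
The graph $X_r$ remains connected if the edges labelled $o_1$ are removed. The group $Q:=D_k\times R$ acts on it, preserving numbers and labels, and transitively on the vertices of each type. A vertex stabilizer acts on the short edges trivially or as a double transposition. By Lemma~\ref{lem:pair}(i), we can therefore fix a $Q$-invariant orientation of $X_r$.

Let $Q$ act diagonally on the complete complex $X_1\times X_2$. The orbit of a vertex is determined by its type and its \textbf{position} $(x,y)\in\{1,\dots,k\}\times W$. We call $x$ its \textbf{column}. Since $D_k$ acts freely on $(\Z/2k\Z)^2$, the stabilizer of a vertex of $X_1\times X_2$ fixes all short and flat edges at that vertex. It is trivial if $y$ is free.

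\subsection{The switches}

Let $G_1$ and $G_2$ be simple Radu groups, with left ideals $J_1$ and $J_2$. Let $\Phi_r$ be given by Lemma~\ref{lem:line} for $J_r$ and $d=d_r$. In Case~A we assume condition (iii) of Theorem~\ref{main:cocompact}, and we take for $N\geq2$ any common period of the functions in $\Phi_1\cup\Phi_2$. In both cases, Lemma~\ref{lem:pair} lets us view the elements of $\Phi_r$ as functions on $W\times\{0,1\}$.

A \textbf{horizontal task} is a function in $\Phi_1$, one of the two orbits of long edges of $X_1$, or a flat label of $X_1$ other than $o_1,o_2$. \textbf{Vertical tasks} are defined likewise from $\Phi_2$ and $X_2$. Number all the tasks by $m=1,\dots,M$ and set $k:=3M+2$. Task $m$ will use only the columns $3m$ and $3m+1$. The columns $3m-1$ with $1\leq m\leq M$ are called \textbf{guard columns}.

Each of our horizontal switches has as left side the vertical edge $o_1$ at a vertex of type $(0,0)$. We specify the position of this vertex and the permutation of the bottoms.

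\begin{enumerate}[(a)]
\item Suppose that the horizontal task $m$ is a function $\varphi$. For each $y\in W$:
\begin{itemize}
\item if $\varphi(y,0)+\varphi(y,1)=1$, transpose at $(3m,y)$ the two short edges leading to column $3m+1$;
\item if $\varphi(y,1)=1$, transpose $o_1$ and $o_2$ at $(3m,y)$;
\item if $\varphi(y,0)=1$, transpose $o_1$ and $o_2$ at $(3m+1,y)$.
\end{itemize}
\item Suppose that the horizontal task $m$ is an orbit of long edges or a flat label. Choose a free $y$ and an edge $a$ of this kind at $(3m,y)$ whose two endpoints have the same position (Lemma~\ref{lem:pair}(iii)). Apply the $3$-cycle $(a\ o_1\ o_2)$ at $(3m,y)$.
\item Choose a free $y$, and let $s,s'$ be the two short edges at $(1,y)$ that stay in column $1$. Apply $(s\ o_1)(s'\ o_2)$ at $(1,y)$.
\end{enumerate}
The vertical switches are obtained by exchanging the two directions, using the vertical tasks in (a) and (b), and column $k$ in place of column $1$ in (c). All these switches involve disjoint sets of squares, and \emph{no switched square has a vertex in a guard column}.

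The switches of kind (a) permute edges that are parallel in $X_1\times X_2$. We perform them there, at all vertices of the indicated positions. The result is a complete complex $\widehat Z$ on which $Q$ still acts.

The switches of kinds (b) and (c) are performed in $Q\backslash\widehat Z$. This makes sense because all the bottoms in such a horizontal switch end at the same position, and the quotient has only one vertical edge $o_1$ at a given vertex, so the squares share their right side. The vertical switches are symmetric. All vertices involved have trivial stabilizers.

Lemma~\ref{lem:develop} now gives a complex $Z$ and a group $\Gamma$ acting on $T_1\times T_2$ with quotient $Z$. The action is faithful, since some vertex stabilizers are trivial. By Lemma~\ref{lem:pair}(ii), $\Gamma$ is a lattice in $\Aut(T_1)^+\times\Aut(T_2)^+$. It is cocompact in Case~A and non-uniform in Case~B. Positions, flat labels, the kinds of edges, and the orientations of the horizontal and of the vertical edges at each vertex all lift to $T_1\times T_2$ and are $\Gamma$-invariant.

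\section{The projections}\label{sec:projections}

Let $H$ be the closure of the projection of $\Gamma$ to $\Aut(T_1)$. We write $J=J_1$ and $\Phi=\Phi_1$, and we let $Y_0,Y_1$ be the sets defining $G_1$. Our aim is to prove that $H$ is conjugate to $G_1$. The argument for the second projection is the same.

We shall use the following elements. Let $(v,w)$ be a vertex of $T_1\times T_2$ with $w$ of type $0$. Starting from it, follow the vertical edge $o_1$ and then the vertical edge $o_2$, arriving at $(v,w^*)$. The two vertices have the same image in $Z$. We say that $\gamma\in\Gamma$ is \textbf{attached to} $(v,w)$ if $\gamma(v,w^*)=(v,w)$. Such an element exists, and it fixes $v$.

\begin{lemma}\label{lem:attached}
Let $\gamma$ be attached to $(v,w)$, and let $[v,v']\times\{w\}$ be a short or flat edge with an endpoint in a guard column. Then $\gamma$ is attached to $(v',w)$.
\end{lemma}

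\begin{proof}
The two squares of $[v,v']\times[w,w^*]$ are not switched. Hence the path $\{v'\}\times[w,w^*]$ is also labelled $o_1,o_2$, and the edges $[v,v']\times\{w^*\}$ and $[v,v']\times\{w\}$ have the same image in $Z$. This image has only one lift at $(v,w)$, because vertex stabilizers fix short and flat edges. So $\gamma$ sends the first edge to the second.
\end{proof}

\subsection{Boundary \texorpdfstring{$2$}{2}-transitivity}

\begin{lemma}\label{lem:isradu}
$H$ is a Radu group.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of $T_1$, and let $\hat v$ be a vertex of $X_1$ of the same type. The switches did not change the $1$-skeleton, so the graph of groups $\Gamma(v)\backslash(\{v\}\times T_2)$ is the quotient of $\{\hat v\}\times X_2$ by $Q(\hat v)$. The permutation group $F$ induced by $\Gamma(v)$ on $E(v)$ is the holonomy group of this graph of groups.

Identify with $E(\hat v)$ the horizontal edges at each vertex of $\{\hat v\}\times X_2$. The holonomy along an edge of $X_2$ is then a permutation of $E(\hat v)$. By (S2) it is trivial unless the edge is labelled $o_1$. As the other edges form a connected graph, $F$ contains the group induced by $Q(\hat v)$ and the permutation carried by each edge $o_1$.

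Each horizontal switch of kind (b) or (c) has one vertical side over each type of vertex of $T_1$, and no other horizontal switch has that side. Conjugating by $Q(\hat v)$, we see that $F$ contains $(a\ o_1\ o_2)$ for every long or flat edge $a\neq o_1,o_2$. It also contains $(s\ o_1)(s'\ o_2)$ for both pairs $\{s,s'\}$ of parallel short edges, and therefore $(a\ s\ s')$. The supports of these $3$-cycles cover $E(\hat v)$ and form a connected family, so $F\geq\Alt(d_1)$.

It remains to check the last hypothesis of Proposition~\ref{prop:ball}. Consider a horizontal switch of kind (b), at $(3m,y)$. Take $(v,w)$ at position $(3m-1,y)$, with $w$ of type $0$ and $v$ of either type, and let $\gamma$ be attached to it. Let $(v',w)$ be a neighbor along a flat edge, and $(v'',w)$ a neighbor at position $(3m,y)$ along a short edge. By Lemma~\ref{lem:attached}, $\gamma$ is attached to both. These three vertices have trivial stabilizers, so at each of them the local action of $\gamma$ is given by the holonomy of the loop $o_1,o_2$ in $Z$. It is trivial at $v$ and $v'$, and is a $3$-cycle at $v''$. Hence $\gamma$ projects into $H_1(v)\cap H_1(v')$ but not into $H_2(v)$.
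\end{proof}

\subsection{Computing the signs}

For each vertex $w$ of $T_2$, the fibre $T_1\times\{w\}$ defines an orientation $\omega_w$ of $T_1$. By $\Gamma$-invariance, we have
\begin{equation}\label{eq:cocycle}
c_{\omega_w}(\gamma_1)=\omega_{\gamma_2^{-1}(w)}-\omega_w\qquad\text{for all }\gamma=(\gamma_1,\gamma_2)\in\Gamma.
\end{equation}

\begin{lemma}\label{lem:signs}
\begin{enumerate}[(i)]
\item We have $H\leq G_{\omega_w}(Y_0,Y_1)$ for every $w$.
\item Let $\gamma$ be attached to a vertex $(v,w)$ of type $(i,0)$ and position $(x,y)$. Let $\rho\in\Pi$ and let $\omega$ be any orientation of $T_1$. Then $(\rho\,c_\omega(\gamma_1))(v)$ equals $(\rho\varphi)(y,i)$ if $x=3m$ and task $m$ is $\varphi\in\Phi$. It equals $0$ if $x$ is a guard column.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\Pi$ acts on functions $\psi$ on the vertical edges of $Z$. Here $e_i$ retains the edges joining types $(i,0)$ and $(i,1)$, and $(\Delta\psi)(b)$ is the sum of $\psi$ over the opposite sides of the $d_1$ squares containing a lift of $b$. For each edge $\varepsilon$ of $T_2$, the map sending $\psi$ to the function $u\mapsto\psi(\{u\}\times\varepsilon)$ on $T_1$ is $\Pi$-linear.

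Call the columns $3m$ and $3m+1$ \emph{marked} if task $m$ is a function in $\Phi$. Let $\mathcal M$ be the space of functions supported on the vertical edges $o_1$ in marked columns. We write such a function as $\psi(x,y,i)$. Before any switch is performed, the short edges cancel in pairs in the sum defining $\Delta$, and the number of flat edges has the parity of $d_1$. By Lemma~\ref{lem:pair}(iv), $\mathcal M$ is then a $\Pi$-module, and $\Delta$ acts on each column by formula~\eqref{eq:line}.

This remains true after the switches. Horizontal switches do not change $\Delta$, by (S3). A vertical switch only changes the pairing between vertical edges that start in unmarked columns, and functions in $\mathcal M$ vanish on those.

Now let $\sigma(b)\in\F_2$ be $1$ if the holonomy along the vertical edge $b$ reverses the orientation of the horizontal edges. Before the switches, $\sigma=0$. By (S2), only the horizontal switches of kind (a) contribute to $\sigma$, the other horizontal switches being even. If task $m$ is $\varphi\in\Phi$, the three transpositions of (a) add $1$ respectively at
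$$\{(3m,y,0),(3m+1,y,1)\},\quad\{(3m,y,0),(3m,y,1)\},\quad\{(3m+1,y,0),(3m+1,y,1)\}.$$
Summing these contributions gives $\sigma\in\mathcal M$ and
$$\sigma(3m,y,i)=\sigma(3m+1,y,i)=\varphi(y,i).$$
In particular $J\sigma=0$.

If $\varepsilon=[w,w']$ is an edge of $T_2$, then $\omega_{w'}-\omega_w$ is the function $u\mapsto\sigma(\{u\}\times\varepsilon)$. So $J$ annihilates $\omega_{w'}-\omega_w$ for adjacent $w,w'$, and hence for all $w,w'$. With \eqref{eq:cocycle}, this proves (i).

For (ii), we may take $\omega=\omega_w$ by Lemma~\ref{lem:orient}(ii). Then $c_\omega(\gamma_1)=\omega_{w^*}-\omega_w$. Thus $(\rho\,c_\omega(\gamma_1))(v)$ is the sum of the values of $\rho\sigma\in\mathcal M$ on the vertical edges $o_1$ and $o_2$ at the image of $(v,w)$. This sum is $(\rho\sigma)(x,y,i)$, as required.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proposition}\label{prop:closure}
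We have $H=G_{\omega_w}(Y_0,Y_1)$ for every vertex $w$ of $T_2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:isradu}, we can apply Theorem~\ref{thm:radu} to $H$. This gives an orientation $\omega'$ and sets $Y_0',Y_1'$, with corresponding $\rho_t'$ and $\tau_t'$. We claim that $\rho'_t\in J$ for $t=0,1$.

Put $i=\tau_t'$. Let $\varphi\in\Phi$ be task $m$, and let $y\in W$. Choose a vertex $(v,u)$ of type $(i,0)$ and position $(3m,y)$, and let $\gamma$ be attached to it. Follow a horizontal short edge into the guard column $3m-1$, and then a horizontal flat edge. We reach a vertex $(v',u)$ of the same type, to which $\gamma$ is attached by Lemma~\ref{lem:attached}. The function $\rho_t'\,c_{\omega'}(\gamma_1)$ is constant on $V_i$, so Lemma~\ref{lem:signs}(ii) gives
$$(\rho_t'\varphi)(y,i)=(\rho_t'\,c_{\omega'}(\gamma_1))(v)=(\rho_t'\,c_{\omega'}(\gamma_1))(v')=0.$$
Since $\rho_t'=e_i\rho_t'$, we get $\rho_t'\varphi=0$ for all $\varphi\in\Phi$. The claim follows from Lemma~\ref{lem:line}.

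The claim and Lemma~\ref{lem:signs}(i) yield
$$G_{\omega'}(Y_0,Y_1)\leq G_{\omega'}(Y_0',Y_1')\leq H\leq G_{\omega_w}(Y_0,Y_1).$$
By Lemma~\ref{lem:orient}(i), the two outer groups are conjugate by an automorphism fixing a vertex $v$. Their stabilizers of $v$ thus induce groups of the same order on each ball around $v$. Being closed and nested, these stabilizers are equal. Both groups are transitive on the vertices of the type of $v$, so they are equal too.
\end{proof}

By Proposition~\ref{prop:closure} and its counterpart for $T_2$, we may conjugate $\Gamma$ in $\Aut(T_1)\times\Aut(T_2)$ so that the closures of its projections are $G_1$ and $G_2$. Then $\Gamma$ is a lattice in $G_1\times G_2$ with dense projections.

\begin{proof}[Proof of Theorem~\ref{main:cocompact}]
By Proposition~\ref{prop:obstruction}, only the implication from (iii) to (i) and the last assertion remain. Use Case~A, where $e+6=10$. The group $\Gamma$ acts freely on $T_1\times T_2$, so it is torsion-free, and $Z$ is a finite classifying space for it. There are $kN$ positions, so the Euler characteristic of $\Gamma$ is $kN(d_1-2)(d_2-2)$. Since $k$ does not depend on $N$, letting $N$ vary gives infinitely many isomorphism classes.
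\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:nonuniform}]
Use Case~B, where $e+6=12$ and no assumption on $J_1$ and $J_2$ is needed.
\end{proof}

\end{document}
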